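\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\Spread}{\textsc{Point Spreading}}
\newcommand{\Pack}{\textsc{Disk Packing}}
\newcommand{\defproblem}[3]{\begin{center}\fbox{\parbox{0.93\textwidth}{#1\\[3pt]
\begin{tabular}{@{}p{1.4cm}p{0.78\textwidth}@{}}
\emph{Input:} & #2\\ \emph{Task:} & #3
\end{tabular}}}\end{center}}

\title{Spreading Points and Packing Equal Disks\\ in a Convex Pentagon Are NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
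\maketitle

\begin{abstract}
We study two classical questions about a convex polygon and an integer $k$. Can $k$ points be placed in the polygon at pairwise distance at least $1$? Can $k$ unit disks be packed into it? To our knowledge, neither question was known to be hard for any class of polygons without holes. We prove that both are NP-hard already for convex pentagons. Here $k$ is written in binary, so an instance consists of eleven rational numbers. For convex quadrilaterals, we prove NP-hardness under zero-error randomized reductions. Finally, we show that for general convex polygons both problems stay NP-hard when $k$ is written in unary, and that they cannot be solved in time $2^{o(k)}\cdot|I|^{\Oh(1)}$ unless the Exponential Time Hypothesis fails.
\end{abstract}

\section{Introduction}\label{sec:intro}

Placing objects in a region so that they stay far from each other is one of the basic tasks of discrete and computational geometry. Fomin, Golovach, Inamdar, Saurabh, and Zehavi~\cite{FominSpread} studied its local form, \textsc{Disk Dispersal}, where overlaps between unit disks have to be removed by a few short moves. If any number of moves of any length is allowed, then the initial placement becomes irrelevant, and only the available space matters. This leads to the following two problems, which are the subject of this paper.

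\defproblem{\Spread}{A convex polygon $K$ with rational vertices and an integer $k$.}{Decide whether $K$ contains $k$ points at pairwise distance at least $1$.}

\defproblem{\Pack}{A convex polygon $K$ with rational vertices and an integer $k$.}{Decide whether $K$ contains $k$ pairwise disjoint open unit disks.}

Many relatives of these problems are known to be hard. Packing unit squares into a polygon with holes is NP-hard by the work of Fowler, Paterson, and Tanimoto~\cite{FPT81}, and Baur and Fekete~\cite{BF01} proved inapproximability results for spreading points in such polygons. Fiala, Kratochv\'{\i}l, and Proskurowski~\cite{FKP05} showed that spreading is NP-hard when each point has its own region. Packing disks of different radii into a square is NP-hard by Demaine, Fekete, and Lang~\cite{DFL10}, and packing problems with more general pieces are $\exists\mathbb{R}$-complete~\cite{AMS24}. Fomin et al.~\cite{FominRepack} proved that packing equal disks into a rectangle is NP-hard if some disks are placed in advance. They point out that the complexity without such obstacles is open.

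The closest results for identical pieces in a container without obstacles concern polygonal pieces. Allen and Iacono~\cite{AI12} proved hardness for copies of one simple polygon inside another, and left open the variants in which the polygons are convex or of constant complexity. Abrahamsen and Stade~\cite{AS24} settled a long-standing problem by proving hardness for axis-parallel unit squares in simple, and even orthogonally convex, polygons.

Each of these reductions builds its gadgets from holes, obstacles, reflex corners, individual regions, or pieces of different shapes. None of these features is available for equal disks in a convex polygon. In a pentagon, there is not even a separate part of the boundary for each gadget.

\subsection{Our Results}

Our main result is that five sides suffice for hardness.

\begin{theorem}\label{thm:pentagon}
\Spread{} and \Pack{} are NP-hard for convex polygons with at most five vertices, when $k$ is given in binary.
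\end{theorem}

In particular, it is NP-hard to compute how many unit disks fit into a convex pentagon, and both problems are para-NP-hard when parameterized by the number of vertices. With randomization we can remove one more vertex.

\begin{theorem}\label{thm:quad}
\Spread{} and \Pack{} are NP-hard under zero-error randomized reductions for convex quadrilaterals, when $k$ is given in binary. Hence they have no polynomial-time algorithm on quadrilaterals unless $\mathrm{NP}=\mathrm{ZPP}$.
\end{theorem}

The number of disks in these two theorems is exponential in the input size $|I|$. Our last result shows that the hardness for convex polygons does not depend on this.

\begin{theorem}\label{thm:unary}
\Spread{} and \Pack{} are NP-hard when $k$ is given in unary and the convex polygon has at most $k$ vertices. Unless the Exponential Time Hypothesis (ETH) fails, such instances cannot be solved in time $2^{o(k)}\cdot|I|^{\Oh(1)}$.
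\end{theorem}

An instance of this kind is a system of $\Oh(k^2)$ polynomial inequalities of degree at most two in $2k$ variables. As in~\cite{FominSpread}, it can be decided by the methods of real algebra~\cite[Theorem~13.13]{BPR06}, in time $2^{\Oh(k\log k)}\cdot|I|^{\Oh(1)}$. So the lower bound is tight up to the logarithm in the exponent.

All three reductions use coordinates with polynomially many bits, so they do not prove strong NP-hardness. They also leave the case of rectangles open.

\paragraph{Our approach.}
A parallelogram with sides $M$ and $1$ and angle $60^\circ$ holds $2M+2$ points of the triangular lattice, in two rows. We make it higher by about $3\eps/2$ and shorter by about $M\eps^2/2$. The rows then fit only if they buckle. That buckling saves length is known from the densest packings of an infinite strip, studied by Moln\'ar, Kert\'esz, and F\"uredi; see~\cite{Fur91}. We choose the slopes of the short sides so that the two buckled rows obstruct each other slightly, once in every four points. At each of these \emph{sites}, one row has to yield and lose some length. The loss is a quadratic function of the local height of the polygon. In this way, one slightly tilted side presents exponentially many numbers that have to be divided between the two rows, and we encode quadratic Diophantine problems in this division.

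\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:geometry} contains all of the geometry, and relates packings to solutions of a system of inequalities. Section~\ref{sec:subsets} turns these solutions into sets of sites. The three theorems are proved in Section~\ref{sec:hard}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We work in the Turing machine model, and numbers are written in binary unless stated otherwise. We write $[N]=\{1,\dots,N\}$. The notation $\Oh(z)$ stands for a quantity whose absolute value is at most an absolute constant times $z$.

\paragraph{Points and sequences.}
The coordinates of a point $p$ are $X(p)$ and $Y(p)$, and $|pq|$ is the Euclidean distance. Polygons are closed. A sequence $g_0,\dots,g_{N+1}$ is \emph{concave} if the differences $g_i'=g_i-g_{i-1}$ are non-increasing. An index $i\in[N]$ is a \emph{breakpoint} if $g'_{i+1}<g'_i$. We encode a concave sequence by $N$, its first and last terms, and its breakpoints with their terms. Thus $N$ may be exponential in the length of the encoding.

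\paragraph{Hard problems.}
A \emph{zero-error randomized reduction} runs in expected polynomial time and always outputs an equivalent instance of polynomial size. In \textsc{Subset Sum}, we ask whether some subfamily of $m$ given positive integers has a given sum. In \textsc{Partition}, we ask whether the integers can be split into two parts of equal sum. Both problems are NP-hard~\cite{GJ79}. Under ETH, \textsc{Subset Sum} has no $2^{o(m)}\cdot|I|^{\Oh(1)}$-time algorithm~\cite{JLL16}. We also use the following theorem.

\begin{proposition}[Manders and Adleman~\cite{MA78}; Problem AN1 in~\cite{GJ79}]\label{prop:ma}
Given integers $0\le\alpha<\beta$ and $Z\ge1$, it is NP-hard to decide whether $z^2\equiv\alpha\pmod\beta$ for some $z\in[Z]$.
\end{proposition}

\paragraph{Eisenstein integers.}
These are needed only for Theorem~\ref{thm:quad}. Let $\omega=e^{2\pi\mathrm{i}/3}$. The ring $\mathbb{Z}[\omega]$ has unique factorization, and its units are the sixth roots of unity. The \emph{norm} of $\zeta=p+q\omega$ is $|\zeta|^2=p^2-pq+q^2$. An element whose argument is not a multiple of $\pi/3$ is prime if and only if its norm is a prime number.

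\begin{proposition}[Kubilius; see Theorem~1 in~\cite{Dias14}]\label{prop:kub}
There is a constant $c>0$ such that, for all $x>3$ and $0\le\theta_1\le\theta_2\le2\pi$, the number of primes of $\mathbb{Z}[\omega]$ with norm less than $x$ and argument between $\theta_1$ and $\theta_2$ is
\[
\frac{3(\theta_2-\theta_1)}{\pi}\int_2^x\frac{du}{\log u}+\Oh\bigl(x\,e^{-c\sqrt{\log x}}\bigr).
\]
\end{proposition}

\section{From Packings to Ladders}\label{sec:geometry}

In this section we construct the polygons and describe their packings. The upper boundary of a polygon is specified by a profile.

\begin{definition}
A \emph{profile} consists of an integer $N\ge1$, a rational $0<\eta\le10^{-3}/N$, and a concave sequence of rationals $\eta_0,\dots,\eta_{N+1}$ with $|\eta_i-\eta|\le\eta/100$ for all $i$.
\end{definition}

Fix a profile and put $M=2N+3$. Let $H\colon\mathbb{R}\to\mathbb{R}$ be the concave piecewise linear function with $H(2i+\frac32)=\eta_i$ whose slope changes only at the points $2i+\frac32$ with $i$ a breakpoint. Its slopes are at most $\eta/100$ in absolute value, and $0<H\le1.1\eta$ on $[0,M+1]$. For $0\le j\le M$, put $d_j=1+H(j+\frac12)$. Thus $d_{2i+1}=1+\eta_i$.

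The next definition describes the rescaled heights of the points in the lower and the upper row.

\begin{definition}
A \emph{ladder} is a pair of real sequences $y=(y_0,\dots,y_M)$ and $v=(v_0,\dots,v_M)$ such that
\begin{itemize}
\item[\textup{(L1)}] $y_0=v_0=0$ and $y_M=v_M=d_M$;
\item[\textup{(L2)}] $0\le y_j\le v_j\le d_j$ for $0<j<M$;
\item[\textup{(L3)}] $y_{j+1}\le v_j+1$ for $0\le j<M$.
\end{itemize}
The \emph{gain} of a sequence $y$ is $G(y)=\sum_{j=0}^{M-1}(y_{j+1}-y_j)^2$.
\end{definition}

Let $(y^\circ,v^\circ)$ be the ladder with $y_j^\circ=\frac13$ and $v_j^\circ=\frac23$ for $0<j<M$. It satisfies every inequality in (L2) and (L3) with slack at least $\frac13$. This gives the following observation.

\begin{observation}\label{obs:mix}
Suppose that $(y,v)$ has entries $\Oh(1)$, satisfies \textup{(L1)}, and violates each inequality in \textup{(L2)} and \textup{(L3)} by at most $\xi\ge0$. For $0\le\lambda\le1$, the pair $(1-\lambda)(y,v)+\lambda(y^\circ,v^\circ)$ satisfies \textup{(L1)} and has slack at least $\lambda/3-\xi$ in each of these inequalities. Its gains differ from those of $(y,v)$ by $\Oh(M\lambda)$.
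\end{observation}

The rest of the section proves the next lemma.

\begin{lemma}\label{lem:geometry}
For each of \Spread{} and \Pack{}, there is a polynomial-time algorithm that, given a profile with $b$ breakpoints and rationals $A,B\in[M-1,M+1]$ and $0<\gamma\le1$, outputs an instance with $k=2M+2$ and at most $b+4$ vertices such that:
\begin{itemize}
\item[\textup{(i)}] if some ladder has $G(y)\ge A+\gamma$ and $G(v)\ge B+\gamma$, then it is a yes-instance;
\item[\textup{(ii)}] if it is a yes-instance, then some ladder has $G(y)\ge A-\gamma$ and $G(v)\ge B-\gamma$.
\end{itemize}
\end{lemma}

\paragraph{The polygon.}
We first define a polygon $K$ with real vertices; see Figure~\ref{fig:ladder}. Let
\[
\eps=\Bigl(\frac{\gamma}{C_0M^3}\Bigr)^2,
\]
where $C_0$ is a sufficiently large integer constant. The constants hidden in $\Oh(\cdot)$ do not depend on $C_0$. Define unit vectors $u=(a,h)$ and $u'=(a',h')$ with positive coordinates by
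\[
h=\frac{\sqrt3}{2}+\frac\eps2,\qquad a'=a+\frac{\eps^2}{2}(A-B).
\]
Then $a=\frac12-\frac{\sqrt3}{2}\eps+\Oh(\eps^2)$ and $h'=h+\Oh(\eps^2)$. Put
\[
T(X)=h+\eps\bigl(1+H(X)\bigr),\qquad L=M+a-\frac{\eps^2}{2}B,\qquad r=(L,T(L)).
\]
The polygon $K$ is bounded from below by the line $Y=0$ and from above by the graph of $T$. Its left side lies on the line through the origin with direction $u$. Its right side lies on the line through $r$ with direction $u'$. Since $T$ is concave, $K$ is convex. It has $b+4$ vertices and lies in $[0,L]\times[0,\frac{\sqrt3}{2}+2\eps]$. We note that
\begin{equation}\label{eq:lengths}
L-a'=M-\frac{\eps^2}{2}A,\qquad L-a=M-\frac{\eps^2}{2}B,\qquad T(L)=h+\eps d_M+\Oh(\eps^2).
\end{equation}

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=1.7]
\draw[thick,fill=black!5] (0,0)--(6.876,0)--(7.4,1.18)--(0.524,1.18)--cycle;
\foreach \n/\lo/\hi in {0/0/0.9,1/0.2/1.18,2/0/0.98,3/0.28/1.18,4/0/0.9,5/0.2/1.18,6/0/0.98,7/0.28/1.18}{
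  \coordinate (p\n) at (\n,\lo); \coordinate (q\n) at (\n+0.4,\hi);}
\draw[gray] (p0)--(q0)--(p1)--(q1)--(p2)--(q2)--(p3)--(q3)--(p4)--(q4)--(p5)--(q5)--(p6)--(q6)--(p7)--(q7);
\draw[blue,thick] (p0)--(p1)--(p2)--(p3)--(p4)--(p5)--(p6)--(p7);
\draw[red,thick] (q0)--(q1)--(q2)--(q3)--(q4)--(q5)--(q6)--(q7);
\foreach \n in {0,...,7}{
  \fill (p\n) circle (1.1pt); \fill (q\n) circle (1.1pt);
  \node at (\n,-0.17) {$p_{\n}$}; \node at (\n+0.4,1.35) {$q_{\n}$};}
\end{tikzpicture}
\caption{The polygon $K$ and the two buckled rows for $N=2$ (not to scale). At site $i$, the point $q_{2i}$ should be low and $p_{2i+1}$ should be high, but they obstruct each other. The upper row yields at site $1$, and the lower row yields at site $2$.}\label{fig:ladder}
\end{figure}

Both directions of the proof use the same calculation. Suppose that $y_j,v_j=\Oh(M)$ and
\begin{equation}\label{eq:position}
p_j=\bigl(j+\Oh(M^3\eps^2),\ \eps y_j+\Oh(\eps^2)\bigr),\qquad
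q_j=\bigl(j+a+\Oh(M^3\eps^2),\ h+\eps v_j+\Oh(\eps^2)\bigr).
\end{equation}
We have $a^2+h^2=1$ and $(1-a)^2+h^2=2-2a=1+\sqrt3\eps+\Oh(\eps^2)$. Therefore,
\begin{equation}\label{eq:distance}
\begin{aligned}
|p_jq_j|^2&=1+\sqrt3\,\eps\,(v_j-y_j)+\Oh(M^3\eps^2),\\
|q_jp_{j+1}|^2&=1+\sqrt3\,\eps\,(v_j+1-y_{j+1})+\Oh(M^3\eps^2).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:sound}
If $K$ contains $2M+2$ points at pairwise distance at least $1$, then some ladder has $G(y)\ge A-\gamma$ and $G(v)\ge B-\gamma$.
\end{lemma}

\begin{proof}
Name the points $p_0,q_0,p_1,q_1,\dots,p_M,q_M$ from left to right.

\medskip\noindent\textbf{The points form two rows.}
Each of the $2M+1$ horizontal gaps between consecutive points is at least $\bigl(1-(\frac{\sqrt3}{2}+2\eps)^2\bigr)^{1/2}=\frac12-\Oh(\eps)$. These gaps, together with $X(p_0)$ and $L-X(q_M)$, add up to $L\le M+\frac12$. Hence each gap is $\frac12+\Oh(M\eps)$, and $X(p_0)$ and $L-X(q_M)$ are $\Oh(M\eps)$. Consecutive points therefore differ in height by at least $\frac{\sqrt3}{2}-\Oh(M\eps)$. So one of any two consecutive points has height $\Oh(M\eps)$, and the other has height $h+\Oh(M\eps)$. The left side of $K$ gives $Y(p_0)\le X(p_0)h/a=\Oh(M\eps)$. Thus all $p_j$ are low and all $q_j$ are high, and the numbers
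\[
y_j=Y(p_j)/\eps,\qquad v_j=(Y(q_j)-h)/\eps
\]
are $\Oh(M)$.

\medskip\noindent\textbf{The ends.}
Put $\sigma=X(q_0)-a$ and $\sigma'=L-X(p_M)-a'$. Both are $\Oh(M\eps)$. The points $p_0,q_0$ lie in the right triangle with vertices $(0,0)$, $(a+\sigma,0)$, and $(1+\sigma/a)u$. Its diameter is $1+\sigma/a$, so $\sigma\ge0$. Moreover,
\[
Y(p_0)\ge0,\qquad Y(q_0)\le h+\Oh(\sigma),\qquad Y(q_0)-Y(p_0)\ge\sqrt{1-(a+\sigma)^2}=h-\Oh(\sigma).
\]
Similarly, $p_M,q_M$ lie in the triangle formed by the vertical line through $p_M$ and the lines of the two sides of $K$ that meet at $r$. One side of this triangle has length $1+\sigma'/a'$. The other two have lengths $\frac12+\Oh(M\eps)$ and $\frac{\sqrt3}{2}+\Oh(M\eps)$, which are less than $1$. So $\sigma'\ge0$. Moreover,
\begin{gather*}
Y(q_M)\le T(L)+\Oh(M\eps^2),\qquad Y(p_M)\ge T(L)-h'-\Oh(\sigma'),\\
Y(q_M)-Y(p_M)\ge\sqrt{1-(a'+\sigma')^2}=h'-\Oh(\sigma').
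\end{gather*}
Together with \eqref{eq:lengths}, these inequalities give
\begin{equation}\label{eq:ends}
y_0,v_0=\Oh(\sigma/\eps),\qquad y_M,v_M=d_M+\Oh(\sigma'/\eps+M\eps).
\end{equation}

\medskip\noindent\textbf{The lengths of the rows.}
Since $|p_jp_{j+1}|\ge1$, we have
\begin{equation}\label{eq:step}
X(p_{j+1})-X(p_j)\ge1-\frac{\eps^2}{2}(y_{j+1}-y_j)^2-\Oh(M^4\eps^4).
\end{equation}
The same holds for the $q_j$ and $v_j$. By \eqref{eq:lengths}, the horizontal extent of the lower row is at most $M-\eps^2A/2-\sigma'$, and that of the upper row is at most $M-\eps^2B/2-\sigma$. Summing \eqref{eq:step} over $j$, we obtain
\[
\frac{\eps^2}{2}\bigl(G(y)-A\bigr)\ge\sigma'-\Oh(M^5\eps^4),\qquad
\frac{\eps^2}{2}\bigl(G(v)-B\bigr)\ge\sigma-\Oh(M^5\eps^4).
\]
It follows that $G(y)\ge A-\Oh(M^5\eps^2)$ and $G(v)\ge B-\Oh(M^5\eps^2)$. Both gains are $\Oh(M^3)$, so it also follows that $\sigma,\sigma'=\Oh(M^3\eps^2)$. Each step in \eqref{eq:step} is at least $1-\Oh(M^2\eps^2)$. Adding up the steps from the left end of a row bounds the $X$-coordinate of each of its points from below, and adding them up from the right end bounds it from above. This proves \eqref{eq:position}.

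\medskip\noindent\textbf{The ladder.}
As the points lie in $K$, we have $y_j\ge0$ and $v_j\le d_j+\Oh(M\eps)$. Together with \eqref{eq:distance} and \eqref{eq:ends}, this shows that (L1)--(L3) hold up to an error of $\Oh(M^3\eps)$. In particular, all entries are $\Oh(1)$. Reset the four end values as in (L1), and apply Observation~\ref{obs:mix} with $\lambda=3\xi=\Oh(M^3\eps)$. The result is a ladder, and the gains have changed by $\Oh(M^4\eps)$. By the choice of $\eps$, the total error $\Oh(M^4\eps+M^5\eps^2)$ is at most $\gamma$.
\end{proof}

In the converse direction we leave some room, which will pay for rounding the vertices.

\begin{lemma}\label{lem:complete}
If some ladder has $G(y)\ge A+\gamma$ and $G(v)\ge B+\gamma$, then $K$ contains $2M+2$ points at pairwise distance at least $1+\eps^3$.
\end{lemma}

\begin{proof}
Apply Observation~\ref{obs:mix} with $\xi=0$ and $\lambda=\sqrt\eps$. We obtain a ladder $(y,v)$ with slack at least $\sqrt\eps/3$ in (L2) and (L3), and with $G(y)\ge A+\gamma/2$ and $G(v)\ge B+\gamma/2$. Put
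\[
p_0=(0,0),\qquad q_0=(1+\eps^3)u,\qquad p_M=r-(1+\eps^3)u',\qquad q_M=r.
\]
These four points lie on the boundary of $K$. For $0<j<M$, put $Y(p_j)=\eps y_j$ and $Y(q_j)=h+\eps v_j$. By \eqref{eq:lengths}, the four end points obey the same formulas up to $\Oh(\eps^2)$.

The horizontal gap that puts $p_j$ and $p_{j+1}$ at distance exactly $1+\eps^3$ is
\[
\ell_j=1-\frac{\eps^2}{2}(y_{j+1}-y_j)^2+\Oh(\eps^3).
\]
The sum of the $\ell_j$ is at most $M-\eps^2A/2-\eps^2\gamma/4+\Oh(M\eps^3)$. This is less than $X(p_M)-X(p_0)=M-\eps^2A/2-\eps^3a'$. So we can choose $X(p_1),\dots,X(p_{M-1})$ such that $X(p_{j+1})-X(p_j)\ge\ell_j$ for all $j$. We treat the upper row in the same way. All these gaps are at least $1-\Oh(\eps^2)$, and adding them up from both ends gives \eqref{eq:position}.

Neighbors in a row, and the pairs $p_0q_0$ and $p_Mq_M$, are far enough apart by construction. By \eqref{eq:distance}, every other pair $p_jq_j$ and every pair $q_jp_{j+1}$ has squared distance at least
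\[
1+\eps^{3/2}/\sqrt3-\Oh(M^3\eps^2)\ge(1+\eps^3)^2,
\]
because $M^3\sqrt\eps\le1/C_0$. All remaining pairs have horizontal distance at least $\frac32-\Oh(\eps)$.

Finally, let $0<j<M$. The points $p_j$ and $q_j$ lie between the left and right sides of $K$, at a constant distance from both. We have $Y(p_j)\ge0$ and
\[
Y(q_j)\le h+\eps d_j-\eps^{3/2}/3\le T(X(q_j)),
\]
since $T(X(q_j))=h+\eps d_j+\Oh(\eps^2)$. Hence all points lie in $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
Let $K^+$ be the polygon obtained by moving the line of each side of $K$ outwards by $\frac12$. It has $b+4$ vertices, and a disk of radius $\frac12$ lies in $K^+$ if and only if its center lies in $K$. Each vertex of $K$ or $K^+$ is obtained from the input by a constant number of arithmetic operations and square roots. So it can be approximated to polynomially many bits in polynomial time. Both polygons contain the disk of radius $\frac14$ around $o=(2,\frac25)$.

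Let $R\in\{K,K^+\}$. Replace each vertex of $R$ by a rational point of $R$ at distance at most $\eps^3/10$ from it, by moving the vertex slightly towards $o$ and rounding. Let $\widetilde R\subseteq R$ be the convex hull of the new points. The support functions of $R$ and $\widetilde R$ differ by at most $\eps^3/10$ on unit vectors. Hence $\widetilde R$ contains every point whose $\eps^3/5$-neighborhood lies in $R$.

For \Spread{} we output $\widetilde K$. For \Pack{} we output $\widetilde{K^+}$, scaled by a factor of $2$. A solution of either instance gives $2M+2$ points of $K$ at pairwise distance at least $1$, so (ii) follows from Lemma~\ref{lem:sound}. For (i), take the points from Lemma~\ref{lem:complete} and contract them towards $o$ by the factor $1/(1+\eps^3)$. Their pairwise distances remain at least $1$. By convexity, their $\eps^3/5$-neighborhoods now lie in $K$. So the points lie in $\widetilde K$, and the disks of radius $\frac12$ around them lie in $\widetilde{K^+}$.
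\end{proof}

\section{From Ladders to Sets of Sites}\label{sec:subsets}

We now show that a ladder with large gains amounts to a binary choice at each \emph{site} $i\in[N]$. Fix a profile. For $t=(t_1,\dots,t_N)$ in the box $\mathcal{B}=\prod_{i=1}^N[0,\eta_i]$, define
\[
P(t)=\sum_{i=1}^N(2t_i+t_i^2),\qquad
E(t)=\sum_{i=1}^Nt_i(\eta_i-\eta_{i-1})-2\sum_{i=1}^Nt_i(\eta_i-t_i).
\]
Extend $t$ by $t_0=0$ and $t_{N+1}=\eta_{N+1}$, and for $0\le i\le N+1$ put
\[
y^t_{2i}=0,\qquad v^t_{2i}=t_i,\qquad y^t_{2i+1}=1+t_i,\qquad v^t_{2i+1}=1+\eta_i.
\]
Then $(y^t,v^t)$ is a ladder. At site $i$, its upper row yields by $t_i$ and its lower row yields by $\eta_i-t_i$.

For $i\in[N]$, the terms of $G(y^t)$ that contain $t_i$ add up to $2(1+t_i)^2$. Those of $G(v^t)$ add up to $(1+\eta_{i-1}-t_i)^2+(1+\eta_i-t_i)^2$. Expanding the squares gives
\begin{equation}\label{eq:gains}
G(y^t)=C_1+2P(t),\qquad G(v^t)=C_2-2\bigl(P(t)-E(t)\bigr),
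\end{equation}
where $C_1$ and $C_2$ are the gains for $t_1=\dots=t_N=0$. Between consecutive breakpoints, these two gains are sums of values of a quadratic polynomial in $i$, so they can be computed in polynomial time. Each of their $M$ terms is within $3\eta$ of $1$. Hence $C_1$ and $C_2$ are within $3M\eta\le0.015$ of $M$.

\begin{lemma}\label{lem:dominate}
For every ladder $(y,v)$ with $G(y),G(v)\ge M-0.1$, there is $t\in\mathcal{B}$ with $G(y^t)\ge G(y)$ and $G(v^t)\ge G(v)$.
\end{lemma}

\begin{proof}
All entries of the ladder lie in $[0,1+1.1\eta]$, so each term of $G(y)$ and $G(v)$ is at most $1+3\eta$. Each term is therefore at least $0.9-3M\eta>0.81$. Thus every step of $y$ and $v$ has absolute value greater than $0.9$, and consecutive steps have opposite signs. Both sequences start at $0$, so they rise from even to odd indices and fall from odd to even indices.

Put $t_i=\min\{v_{2i},\eta_i\}$ for $0\le i\le N+1$. By (L1) and (L3), $t_0=0$ and $t_{N+1}=\eta_{N+1}$. At even indices, $y_{2i}\ge0$ and $v_{2i}\ge t_i$. At odd indices, $v_{2i+1}\le1+\eta_i$ and $y_{2i+1}\le\min\{1+v_{2i},1+\eta_i\}=1+t_i$. So each step of $(y^t,v^t)$ is at least as long as the corresponding step of $(y,v)$.
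\end{proof}

We identify a set $S\subseteq[N]$ with the vertex of $\mathcal{B}$ that has $t_i=\eta_i$ for $i\in S$ and $t_i=0$ otherwise. The second sum in $E$ penalizes all other points of the box, and this allows us to round.

\begin{lemma}\label{lem:round}
Let $P^*,E^*$ be reals and $\xi\ge0$. Suppose that $t\in\mathcal{B}$ satisfies $P(t)\ge P^*-\xi$ and $P(t)-E(t)\le P^*-E^*+\xi$. Then some $S\subseteq[N]$ satisfies
\[
\eta\,|P(S)-P^*|\le4\bigl(E(S)-E^*\bigr)+9\xi.
\]
\end{lemma}

\begin{proof}
Put $\Delta=E(t)-E^*+2\xi$. The assumptions say that $-\xi\le P(t)-P^*\le\Delta-\xi$. Hence $\Delta\ge0$ and $|P(t)-P^*|\le\Delta+\xi$.

Let $S=\{i\in[N]:t_i>\eta_i/2\}$, let $f_i=\min\{t_i,\eta_i-t_i\}$, and let $f=\sum_if_i$. Then $|P(S)-P(t)|\le3f$. We have $|\eta_i-\eta_{i-1}|\le0.02\eta$ and $2t_i(\eta_i-t_i)\ge\eta_if_i\ge0.99\eta f_i$. Hence $E(S)\ge E(t)+0.97\eta f$. Consequently,
\[
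\eta\,|P(S)-P^*|\le3\eta f+\Delta+\xi\le4(0.97\eta f+\Delta)+\xi\le4\bigl(E(S)-E^*+2\xi\bigr)+\xi.\qedhere
\]
\end{proof}

We combine these lemmas into the statement used by all three reductions. Let $g_0,\dots,g_{N+1}$ be a concave sequence of rationals. The \emph{signature} of $S\subseteq[N]$ is
\[
\sig(S)=\Bigl(|S|,\ \sum_{i\in S}g_i,\ \sum_{i\in S}g_i^2,\ \sum_{i\in S}g_i',\ \sum_{i\in S}g_ig_i'\Bigr).
\]
A \emph{target} is a vector $s^*\in\mathbb{Z}\times\mathbb{Q}^4$. An integer $\Lambda$ is a \emph{scale} if $N$, all $g_i$, and all entries of $s^*$ and of all signatures are at most $\Lambda/1000$ in absolute value. For a set $S$, we write $(\delta_0,\delta_1,\delta_2,e_1,e_2)=\sig(S)-s^*$ and
\[
\Phi(S)=(2+2/\Lambda)\,\delta_1+\Lambda^{-3}\delta_2,\qquad \Psi(S)=e_1+\Lambda^{-2}e_2.
\]

\begin{lemma}\label{lem:main}
For each of \Spread{} and \Pack{}, there is a polynomial-time algorithm that, given a concave sequence $g$ with $b$ breakpoints, a target, a scale $\Lambda$, and a rational $0<\mu\le1$, outputs an instance with $k=4N+8$ and at most $b+4$ vertices such that:
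\begin{itemize}
\item[\textup{(i)}] if some $S$ has $\delta_0=0$, $|\Phi(S)|\le\mu/\Lambda$, and $|\Psi(S)|\le\mu$, then it is a yes-instance;
\item[\textup{(ii)}] if it is a yes-instance, then some $S$ has $\delta_0=0$ and $|\Phi(S)|\le4\Psi(S)+27\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eta=\Lambda^{-1}$, $\tau=\Lambda^{-3}$, $\gamma=\mu\Lambda^{-4}$, and $\eta_i=\eta+\tau g_i$. This is a profile with $b$ breakpoints, and
\[
P(S)=(2\eta+\eta^2)|S|+(2+2\eta)\tau\sum_{i\in S}g_i+\tau^2\sum_{i\in S}g_i^2,\qquad
E(S)=\eta\tau\sum_{i\in S}g_i'+\tau^2\sum_{i\in S}g_ig_i'.
\]
Both are linear forms in $\sig(S)$. Let $P^*$ and $E^*$ be their values at $s^*$. Then
\begin{equation}\label{eq:scaled}
P(S)-P^*=\Lambda^{-3}\bigl((2\Lambda^2+\Lambda)\delta_0+\Phi(S)\bigr),\qquad E(S)-E^*=\Lambda^{-4}\Psi(S).
\end{equation}
We apply Lemma~\ref{lem:geometry} with
\[
A=C_1+2P^*-5\gamma,\qquad B=C_2-2(P^*-E^*)-5\gamma.
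\]
Since $|P^*|$, $|E^*|$, and $\gamma$ are at most $1/200$, both $A$ and $B$ are within $0.06$ of $M$.

A set $S$ as in (i) has $|P(S)-P^*|\le\gamma$ and $|E(S)-E^*|\le\gamma$. By \eqref{eq:gains}, its ladder has gains at least $A+\gamma$ and $B+\gamma$. So the output is a yes-instance.

Conversely, a yes-instance gives a ladder with gains at least $A-\gamma$ and $B-\gamma$, which exceed $M-0.1$. By Lemma~\ref{lem:dominate} and \eqref{eq:gains}, some $t\in\mathcal{B}$ satisfies the assumptions of Lemma~\ref{lem:round} with $\xi=3\gamma$. Multiplying the conclusion of that lemma by $\Lambda^4$ and using \eqref{eq:scaled}, we get a set $S$ with
\[
\bigl|(2\Lambda^2+\Lambda)\delta_0+\Phi(S)\bigr|\le4\Psi(S)+27\mu.
\]
Here $\delta_0$ is an integer and $|\Phi(S)|+4|\Psi(S)|+27\mu<\Lambda$. Hence $\delta_0=0$, and (ii) follows.
\end{proof}

\section{Hardness of \Spread{} and \Pack{}}\label{sec:hard}

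It remains to choose the sequence $g$ and the target. Each reduction below outputs the instance given by Lemma~\ref{lem:main}, and so applies to both problems.

\subsection{Pentagons}

A pentagon allows one breakpoint. We force the choice of two sites on the steep part of $g$, placed symmetrically around a fixed position, and one site on the almost flat part. The two symmetric sites produce a square $z^2$, and the third site supplies a multiple of $\beta$.

\begin{proof}[Proof of Theorem~\ref{thm:pentagon}]
Let $(\alpha,\beta,Z)$ be an instance of the problem in Proposition~\ref{prop:ma}. Put
\[
c=Z+5,\qquad i_0=Z^2+1,\qquad N=i_0+c+Z,\qquad \Lambda=10^4\beta N^3,\qquad s=\frac{\beta}{\Lambda^3+\Lambda^2}.
\]
Then $s\le\Lambda^{-2}$ and $(2+2/\Lambda)s=2\beta\Lambda^{-3}$. Define
\[
g_i=-s(i_0-i)\quad\text{for }i\le i_0,\qquad g_i=-(i-i_0)\quad\text{for }i>i_0.
\]
This sequence is concave and has one breakpoint. We take $\mu=\Lambda^{-4}$ and the target
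\[
s^*=(3,\ -2c,\ 2c^2+2\alpha,\ s-2,\ 2c).
\]
All entries of signatures are at most $N^3$ in absolute value, so $\Lambda$ is a scale.

The \emph{left} sites are $i_0-\ell$ for $0\le\ell\le Z^2$, and they have $g_i'=s$. The \emph{right} sites are $i_0+x$ for $1\le x\le c+Z$, and they have $g_i'=-1$. Consider a set $S$ of three sites, of which $n$ are right sites. Let $X_1$ and $X_2$ be the sums of $x$ and $x^2$ over its right sites. Let $L_1$ and $L_2$ be the sums of $\ell$ and $\ell^2$ over its left sites. Then
\[
\sig(S)=\bigl(3,\ -X_1-sL_1,\ X_2+s^2L_2,\ s(3-n)-n,\ X_1-s^2L_1\bigr).
\]
The integer $F=X_2-2c^2-2\alpha-2\beta L_1$ satisfies $|F|\le\Lambda$, and
\begin{align*}
\Phi(S)&=(2+2/\Lambda)(2c-X_1)+\Lambda^{-3}F+\Lambda^{-3}s^2L_2,\\
\Psi(S)&=(1+s)(2-n)+\Lambda^{-2}(X_1-2c)-\Lambda^{-2}s^2L_1.
\end{align*}
In both lines, the last term is at most $\Lambda^{-5}$ in absolute value.

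Suppose that $z^2\equiv\alpha\pmod\beta$ with $z\in[Z]$. Then $z^2=\alpha+\beta\ell$ for some integer $0\le\ell\le Z^2$. Let $S$ consist of the left site $i_0-\ell$ and the right sites $i_0+c\pm z$. We have $n=2$, $X_1=2c$, and $F=0$. By Lemma~\ref{lem:main}(i), the output is a yes-instance.

Conversely, suppose that the output is a yes-instance. By Lemma~\ref{lem:main}(ii), some set of three sites satisfies
\begin{equation}\label{eq:pentagon}
\bigl|(2+2/\Lambda)(2c-X_1)+\Lambda^{-3}F\bigr|\le4(1+s)(2-n)+4\Lambda^{-2}(X_1-2c)+28\Lambda^{-4}.
\end{equation}
If $n=3$, the right-hand side is negative. If $n\le1$, then $2c-X_1\ge c-Z=5$, so the left-hand side exceeds $9$, while the right-hand side is less than $9$. Hence $n=2$. Now the right-hand side is less than $1$, which forces $X_1=2c$. Then \eqref{eq:pentagon} gives $|F|\le28/\Lambda$, so $F=0$.

The two right sites are distinct and $X_1=2c$, so they are $i_0+c\pm z$ for some $z\in[Z]$. Thus $X_2=2c^2+2z^2$, and $F=0$ means that $z^2=\alpha+\beta L_1$.
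\end{proof}

\subsection{Quadrilaterals}

Without a breakpoint, we can still prescribe the number of chosen sites, their sum, and the sum of their squares. We show that this is hard for three sites. The proof encodes numbers in the arguments of Eisenstein primes. It is modeled on the known encoding of numbers in the logarithms of primes, which shows the hardness of finding a divisor in a given interval; Arora and Barak~\cite{AB09} attribute that result to Alon and Kilian.

\begin{lemma}\label{lem:three}
Given integers $N,S_1,S_2$, it is NP-hard under zero-error randomized reductions to decide whether some three distinct elements of $[N]$ have sum $S_1$ and sum of squares $S_2$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_m$ be an instance of \textsc{Partition}. Put $\kappa=1/(10\sum_ja_j)$ and $w=\kappa/(20m)$.

\medskip\noindent\textbf{Finding primes.}
For each $j$, we find a prime $\rho_j\in\mathbb{Z}[\omega]$ with $|\rho_j|\ge10/\kappa$ and $|\arg\rho_j-\kappa a_j|\le2w$. Let $x=2^{\nu^3}$, where $\nu$ is $\lceil\log_2(1/w)\rceil$ plus a sufficiently large integer constant. By Proposition~\ref{prop:kub}, the sector
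\[
\{\zeta:\ |\zeta|^2<x,\ |\arg\zeta-\kappa a_j|\le w\}
\]
contains $\Omega(wx/\log x)$ primes. This remains true if we discard the $\Oh(\kappa^{-2})$ elements of modulus less than $10/\kappa$.

The ratio $q/p$ varies by $\Oh(w)$ over the nonzero points $p+q\omega$ of the sector. So we can compute a rational $s$ such that all these points have $1\le p\le2\sqrt x$ and $q=\lfloor sp\rfloor+\Oh(w\sqrt x)$. We sample uniformly from these $\Oh(wx)$ pairs $(p,q)$. We accept a sample if its norm is a prime number, its modulus is at least $10/\kappa$, and its argument, computed with error at most $w/2$, is within $3w/2$ of $\kappa a_j$. These tests take deterministic polynomial time~\cite{AKS04}. Every accepted sample has the required properties, and the expected number of trials is $\Oh(\log x)$.

\medskip\noindent\textbf{Elements of a given norm.}
Let $D=\prod_j|\rho_j|^2$. If $\zeta\bar\zeta=D$, then $\rho_1$ divides $\zeta$ or $\bar\zeta$, so $\rho_1$ or $\bar\rho_1$ divides $\zeta$. By induction, the elements of norm $D$ are exactly the products of a unit and of one of $\rho_j,\bar\rho_j$ for each $j$. Modulo $\pi/3$, their arguments are the signed sums $\theta=\sum_j\pm\arg\rho_j$. We always have $|\theta|\le0.11<\pi/6$. If the signs satisfy $\sum_j\pm a_j=0$, then $|\theta|\le0.1\kappa$. Otherwise $|\theta|\ge0.9\kappa$.

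\medskip\noindent\textbf{Triples.}
The map
\[
\zeta=p+q\omega\ \longmapsto\ (z_1,z_2,z_3)=(q,\ p-q,\ -p)=\tfrac{2}{\sqrt3}\bigl(\operatorname{Im}\zeta,\ \operatorname{Im}\omega\zeta,\ \operatorname{Im}\omega^2\zeta\bigr)
\]
is a bijection from $\mathbb{Z}[\omega]$ to the integer triples with sum zero, and $z_1^2+z_2^2+z_3^2=2|\zeta|^2$. For $\zeta\ne0$, two entries coincide only if $\arg\zeta\equiv\pi/6\pmod{\pi/3}$. So the entries are distinct when $\zeta$ has norm $D$. In that case,
\[
\max_i|z_i|=\tfrac{2}{\sqrt3}\sqrt D\,\sin\bigl(\tfrac\pi3+|\theta|\bigr)=\sqrt D\,\Bigl(\cos\theta+\frac{\sin|\theta|}{\sqrt3}\Bigr).
\]
This is increasing in $|\theta|\in[0,\pi/6]$. It is at most $\sqrt D(1+0.1\kappa)$ for $|\theta|\le0.1\kappa$. As $\kappa\le0.1$, it is at least $\sqrt D(1+0.4\kappa)$ for $|\theta|\ge0.9\kappa$.

Put $Z=\lceil\sqrt D(1+0.2\kappa)\rceil$. Since $\sqrt D\ge10/\kappa$, we have $Z\le\sqrt D(1+0.3\kappa)$. Thus the \textsc{Partition} instance is solvable if and only if some three distinct integers in $[-Z,Z]$ have sum $0$ and sum of squares $2D$. Shifting by $Z+1$, we output $N=2Z+1$, $S_1=3(Z+1)$, and $S_2=3(Z+1)^2+2D$.
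\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Given $(N,S_1,S_2)$ as in Lemma~\ref{lem:three}, let $g_i=i$. This sequence has no breakpoint. Take the target $(3,S_1,S_2,3,S_1)$, the scale $\Lambda=10^4(N^3+|S_1|+|S_2|)$, and $\mu=\Lambda^{-4}$.

The signature of a solution triple equals the target, so Lemma~\ref{lem:main}(i) applies to it. Conversely, let $S$ be as in Lemma~\ref{lem:main}(ii). We have $e_1=\delta_0=0$ and $e_2=\delta_1$, so
\[
\bigl|(2+2/\Lambda)\delta_1+\Lambda^{-3}\delta_2\bigr|\le4\Lambda^{-2}\delta_1+27\Lambda^{-4}.
\]
As $\delta_1$ and $\delta_2$ are integers of absolute value at most $\Lambda$, this forces first $\delta_1=0$ and then $\delta_2=0$. So $S$ is a solution triple.
\end{proof}

\subsection{Polynomially Many Disks}

For Theorem~\ref{thm:unary}, we hide a \textsc{Subset Sum} instance in a small perturbation of a concave quadratic sequence. To cancel the quadratic part, we use Prouhet's sets
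\[
J_1=\{0,3,5,6\}\qquad\text{and}\qquad J_0=\{1,2,4,7\}.
\]
They have the same size, sum, and sum of squares, and so do their images under any non-constant affine map. Identities of this type were used for subset sums with prescribed moments by Gandikota, Ghazi, and Grigorescu~\cite{GGG18}.

\begin{proof}[Proof of Theorem~\ref{thm:unary}]
Let $a_0,\dots,a_{m-1}$ be an instance of \textsc{Subset Sum} with required sum $a^*$.

\medskip\noindent\textbf{Items.}
Let $\varphi$ assign the values $1,2,4,121$ to the elements of $J_1$ and the values $8,16,32,72$ to the elements of $J_0$. A subset of $\{0,\dots,7\}$ of total value $128$ uses exactly one of the values $121$ and $72$, and hence equals $J_1$ or $J_0$. We create items $1,\dots,8m$ in $m$ blocks. For $0\le j<m$ and $0\le c\le7$, the item $r=8j+c+1$ has weight
\[
w_r=\varphi(c)\,512^j+\begin{cases}a_j\,512^m&\text{if }c=0,\\0&\text{otherwise.}\end{cases}
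\]
Put $w^*=128\sum_{j<m}512^j+a^*512^m$. No carries occur in the lowest $m$ digits in base $512$. So a set of items has weight $w^*$ if and only if it selects $J_0$ or $J_1$ in every block, and the numbers $a_j$ of the blocks with $J_1$ add up to $a^*$.

\medskip\noindent\textbf{Sites.}
Let $N=16m$. The even site $2r$ represents item $r$. With $W=1+\max_rw_r$, define
\[
\chi_0=0,\qquad \chi_{2r-1}=\chi_{2r}=-(w_r+Wr)\quad(1\le r\le8m),\qquad \chi_{N+1}=\chi_N.
\]
The difference $\chi_i'=\chi_i-\chi_{i-1}$ is zero at even sites and negative at odd sites.

Consider the $4m$ sites that represent a choice of $J_0$ or $J_1$ in every block. Their sum $S_1$ and their sum of squares $S_2$ do not depend on the choice. Put
\[
\chi^*=-(w^*+WS_1/2),\qquad U=N\max_i|\chi_i|+|\chi^*|,\qquad B_2=2U,\qquad B_1=10N^3B_2.
\]
The integer sequence $g_i=B_1i-B_2i^2+\chi_i$ is concave, because its second differences are at most $-2B_2+4\max_i|\chi_i|\le0$. We take the target
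\[
s^*=\bigl(4m,\ B_1S_1-B_2S_2+\chi^*,\ 0,\ 4mB_1-B_2(2S_1-4m),\ 0\bigr),
\]
any scale $\Lambda$ with polynomially many bits, and $\mu=1/\Lambda$. For a set $S$ of $4m$ sites, let $\Delta_1=\sum_{i\in S}i-S_1$ and $\Delta_2=\sum_{i\in S}i^2-S_2$. Then
\[
\delta_1=B_1\Delta_1-B_2\Delta_2+\Bigl(\sum_{i\in S}\chi_i-\chi^*\Bigr),\qquad
e_1=-2B_2\Delta_1+\sum_{i\in S}\chi_i'.
\]

\medskip\noindent\textbf{Equivalence.}
The sites of a set of items of weight $w^*$ have $\delta_0=\delta_1=e_1=0$. Then $|\Phi(S)|\le\Lambda^{-2}$ and $|\Psi(S)|\le\Lambda^{-1}$, and Lemma~\ref{lem:main}(i) applies.

Conversely, let $S$ be as in Lemma~\ref{lem:main}(ii). Then $2|\delta_1|<4e_1+1$, and so $|\delta_1|\le2e_1$ by integrality. If $\Delta_1\ne0$, then
\[
|\delta_1|\ge B_1|\Delta_1|-B_2N^3-U>4B_2|\Delta_1|\ge2e_1,
\]
a contradiction. Hence $\Delta_1=0$, and $|\delta_1|\le2\sum_{i\in S}\chi_i'\le0$. It follows that $S$ contains only even sites and that $\delta_1=0$. As $B_2>U$, the latter gives $\Delta_2=0$ and $\sum_{i\in S}\chi_i=\chi^*$. Together with $\Delta_1=0$, this says that the items represented by $S$ have weight $w^*$.

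The instance has $k=64m+8$ and at most $N+4\le k$ vertices. This proves NP-hardness with $k$ in unary. Since $k=\Oh(m)$, it also proves the lower bound under ETH.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:concl}

We have shown that spreading points and packing equal disks are NP-hard in convex polygons. Five sides suffice, and four suffice under randomized reductions. Thus the hardness of these problems needs neither obstacles nor a complicated boundary.

The main remaining question is the one about rectangles in~\cite{FominRepack}. Our quadrilaterals are extremely close to parallelograms with a $60^\circ$ angle, but the reduction uses both the slant of the short sides and the small angle between the long sides. Triangles are open as well. In Theorem~\ref{thm:quad}, randomness is used only to find primes in narrow sectors, and it would be interesting to avoid it. Finally, we do not know whether the two problems are strongly NP-hard for convex polygons, or whether they are fixed-parameter tractable in $k$ when the number of vertices is unbounded.

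\end{document}
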